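\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wh}{\widehat}
\newcommand{\vp}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\ind}{\mathbf{1}}

\begin{document}
\title[The reverse Littlewood--Paley conjecture]{The lossless reverse Littlewood--Paley inequality holds only in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that the reverse Littlewood--Paley inequality for the sphere in $\R^n$ holds with a constant independent of the scale. A power of a logarithm must be lost for every $n\geq 3$ and every $2<p\leq 2n/(n-1)$. In the plane, we prove the inequality without loss for all $2<p\leq 4$. This answers a question of Carbery in every dimension.
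\end{abstract}

\maketitle

\section{Introduction}
We study the best constant in the reverse Littlewood--Paley, or reverse square function, inequality for a curved hypersurface in $\R^n$. This inequality underlies the geometric approach to the Bochner--Riesz and restriction problems; see e.g. \cite{Fef73, Cor82, Car}.

Write $n=d+1$. Let $\phi$ be a real $C^3$ function with nondegenerate Hessian on a neighborhood of the closed unit ball of $\R^d$. The main examples of its graph are pieces of a sphere or a paraboloid. Fix $a>0$. For $0<\delta<1/2$, let $\Xi$ be a maximal $\delta$-separated subset of the ball, and for $\xi\in\Xi$ let
\[ \theta_\xi=\{(\zeta,\omega)\in\R^d\times\R : |\zeta-\xi|\leq a\delta,\ |\omega-\phi(\xi)-\nabla\phi(\xi)\cdot(\zeta-\xi)|\leq a\delta^2\}. \]
Given Schwartz functions $f_\xi$ with Fourier support in $\theta_\xi$, put
\[ f=\sum_{\xi\in\Xi}f_\xi,\qquad S=\Big(\sum_{\xi\in\Xi}|f_\xi|^2\Big)^{1/2}. \]
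We denote by $C_p(\delta)$ the smallest constant such that
\begin{equation}\label{eqn:rlp}
\norm{f}_{L^p(\R^n)}\leq C_p(\delta)\norm{S}_{L^p(\R^n)}
\end{equation}
for all such families. Plancherel's theorem bounds $C_2(\delta)$, and the standard focusing example shows that $C_p(\delta)$ grows at least like a power of $1/\delta$ when $p>2n/(n-1)$.

The optimal reverse Littlewood--Paley conjecture, as formulated by Carbery \cite{Car} for the sphere, asserts that the constant at $p=2n/(n-1)$ is bounded independently of $\delta$. He showed that this would imply the Kakeya maximal and local restriction estimates with the optimal powers of the logarithm. He also asked whether the same uniform bound holds for $2\leq p\leq 2n/(n-1)$.

Our goal is to decide this question for all $n$ and all $p$ in that range. We write $A\les B$ if $A\leq CB$, where $C$ may depend on $n,p,\phi,a$, but not on $\delta$ or $\Xi$.

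\begin{theorem}\label{thm:main}
Let $2<p\leq 2n/(n-1)$. If $n\geq3$, then
\begin{equation}\label{eqn:lower}
C_p(\delta)\ges\Big(\log\frac1\delta\Big)^{\gamma},\qquad \gamma=\frac{(n-2)(p-2)^2}{4p\,\big(2-(n-2)(p-2)\big)}>0.
\end{equation}
If $n=2$, then
\begin{equation}\label{eqn:upper}
C_p(\delta)\les 1,
\end{equation}
with a constant which is also independent of $p$.
\end{theorem}

At the endpoint $p=2n/(n-1)$ we have $\gamma=\frac{n-2}{4n}$. For instance, the $L^3$ inequality in $\R^3$ loses at least $(\log 1/\delta)^{1/12}$.

In $\R^2$, the case $p=4$ of \eqref{eqn:upper} is the classical estimate of Fefferman and C\'ordoba \cite{Fef73, Cor82}. The range $2<p<4$ does not follow by the usual interpolation argument, since the vector-valued projection onto the boxes $\theta_\xi$ is not uniformly bounded. Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{ADHPR} obtained the bound $O((\log 1/\delta)^{1/2-1/p})$ in this range. They noted that a bound independent of $\delta$ for $2<p<2n/(n-1)$ was not known in any dimension.

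In higher dimensions, the inequality with a small loss was established only recently. Temur \cite{Tem1, Tem2} derived critical square function estimates for cones, spheres and elliptic paraboloids from OpenAI's local smoothing theorems. For cones a logarithmic loss at the critical exponent is known to be necessary \cite{CDW, Tem2}, and Cushman, Demeter and Wu \cite{CDW} found its exact order in $\R^3$. A cone has a vanishing principal curvature. We are not aware of an earlier proof that $C_p(\delta)$ is unbounded for the sphere or the elliptic paraboloid at any $2<p\leq 2n/(n-1)$.

Theorem \ref{thm:main} rests on two results. The first concerns Schr\"odinger waves. Let $Q(\zeta)=\frac12\sum_{i=1}^d\pm\zeta_i^2$, with any choice of signs. A \emph{$Q$-wave of frequency at most $R$} is a function
\[ u(x,t)=\int_{\R^d}e^{i(x\cdot\zeta+tQ(\zeta))}h(\zeta)\,d\zeta, \]
where $h$ is smooth and supported in $|\zeta|\leq R$. We write $u(t)=u(\cdot,t)$, and throughout the paper we set
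\[ q=p/2,\qquad w(y)=(1+y^2)^{-1},\qquad W(x)=w(x_1)\cdots w(x_d). \]

\begin{theorem}\label{thm:wave}
Let $n\geq 3$ and $2<p\leq 2n/(n-1)$. For every sufficiently large integer $k$ there is a nonzero $Q$-wave $u$ of frequency at most $3^k$ such that
\begin{equation}\label{eqn:wave}
\int_{-1}^1\norm{u(t)}_p^p\,dt\ges k^{p\gamma}\int_\R\big\||u(t)|^2*W\big\|_q^q\,w(t)\,dt.
\end{equation}
\end{theorem}

The second is a weighted form of the planar $L^2$ and $L^4$ estimates.

\begin{theorem}\label{thm:weight}
Let $n=2$ and let $f$ and $S\not\equiv0$ be as above. There is a positive function $G$ such that for $1<q<2$, with constants independent of $q$,
\begin{equation}\label{eqn:weight}
\int|f|^2G^{q-1}\les\int S^{2q}\qquad\text{and}\qquad\int|f|^4G^{q-2}\les\frac1{q-1}\int S^{2q}.
\end{equation}
\end{theorem}

The conjecture is stated in \cite{Car} in terms of smooth multipliers, and Theorem \ref{thm:wave} disproves that version as well. Let $\{E_\alpha\}$ be boundedly overlapping boxes centered on the unit sphere, with tangential sides $\sim\delta$ and normal side $\sim\delta^2$. Let $\phi_\alpha$ be supported in $E_\alpha$ and adapted to it, meaning that its derivatives of each order are uniformly bounded once $E_\alpha$ is mapped affinely to the unit cube. Suppose that
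\[ \sum_\alpha\phi_\alpha(\eta)=\Phi\big(\delta^{-2}(|\eta|-1)\big) \]
for a fixed $\Phi\in C_c^\infty(\R)$ with $\Phi(0)\neq0$.

\begin{cor}\label{cor:mult}
Let $n\geq3$, $2<p\leq 2n/(n-1)$, and let $\delta$ be small. If
\[ \Big\|\sum_\alpha\phi_\alpha(D)f\Big\|_p\leq K\Big\|\Big(\sum_\alpha|\phi_\alpha(D)f|^2\Big)^{1/2}\Big\|_p \]
for all Schwartz functions $f$, then $K\ges(\log 1/\delta)^\gamma$.
\end{cor}

The wave in Theorem \ref{thm:wave} is a product. In $d-1$ of the space variables we place wave packets with random signs along a Besicovitch configuration, as in Fefferman \cite{Fef71} and Beckner, Carbery, Semmes and Soria \cite{BCSS}. We use Keich's form of the configuration \cite{Keich}. Its role here is to concentrate the $L^p$ norm in a short interval of time. In the remaining variable we take a wave which focuses during that interval, at a scale too fine for the square function to detect. In the plane there is only one space variable, and the two effects cannot be separated.

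For Theorem \ref{thm:weight}, we discard the product $f_\xi\overline{f_{\xi'}}$ at those points where the square function of the caps lying between $\xi$ and $\xi'$ is large. This truncation varies slowly enough to preserve the almost orthogonality of the products observed in \cite{Fef73}. It is related in spirit to the pruning of wave packets by Guth, Maldague and Wang \cite{GMW}.

We do not know whether the exponent $\gamma$ is optimal. We also note that the deduction of the Kakeya estimate in \cite{Car} uses the conjecture only for densities which are constant on each cap. Our examples are not of that form, so they do not decide that special case.

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:mult}}
Here we take Theorems \ref{thm:wave} and \ref{thm:weight} for granted; they are proved in Sections \ref{sec:wave} and \ref{sec:weight}. We need a standard pointwise bound.

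\begin{lem}[cf. \cite{Cor81}]\label{lem:pt}
Let $\psi_j$ be functions on $\R^d$ with $\norm{\psi_j}_{C^d}\les1$, supported in boundedly overlapping balls of radius $O(1)$. Then
\[ \sum_j|\psi_j(D)g|^2\les|g|^2*W. \]
\end{lem}
\begin{proof}
Let $\sum_j|c_j|^2\leq1$, and let $\kappa$ be the inverse Fourier transform of $\sum_jc_j\psi_j$. By Cauchy--Schwarz,
\[ \Big|\sum_jc_j\psi_j(D)g(x)\Big|^2\leq(|g|^2*W)(x)\int|\kappa|^2W^{-1}. \]
Since $W(y)^{-1}\leq(1+|y|^2)^d$, the integral is $\les\norm{\sum_jc_j\psi_j}_{H^d}^2\les1$. Now take the supremum over $(c_j)$.
\end{proof}

In the next two proofs $\delta$ is small, and $k\sim\log1/\delta$ is the largest integer with $3^k\leq\delta^{-1/4}$. Once $Q$ has been specified, $u$ denotes the wave from Theorem \ref{thm:wave}. For a small constant $c>0$, we fix $\chi$ with $\wh\chi\in C_c^\infty((-c,c))$ and $|\chi|\geq1$ on $[-1,1]$, and put
\[ F(x,t)=\chi(t)u(x,t). \]
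This is a Schwartz function whose Fourier transform is supported where $|\zeta|\leq\delta^{-1/4}$ and $|\omega-Q(\zeta)|\leq c$.

\subsection{Proof of Theorem \ref{thm:main}}
We begin with \eqref{eqn:lower}. Since $C_p(\delta)\geq1$, it suffices to consider small $\delta$. Choose an invertible matrix $A$ and the signs in $Q$ so that $\frac12\langle\phi''(0)A\zeta,A\zeta\rangle=Q(\zeta)$. Define
\begin{align*}
T(\zeta,\omega)&=\big(\delta A\zeta,\ \phi(0)+\delta\nabla\phi(0)\cdot A\zeta+\delta^2\omega\big),\\
\Lambda&=\{\nu\in\R^d:\delta A\nu\in\Xi,\ |\nu|\leq2\delta^{-1/4}\},\\
\beta(\nu)&=\{(\zeta,\omega):|\zeta-\nu|\leq c,\ |\omega-Q(\zeta)|\leq c\}.
\end{align*}
The preimage under $T$ of the graph of $\phi$ has the form $\omega=Q(\zeta)+O(\delta|\zeta|^3)$. The error is $O(\delta^{1/4})$ for $|\zeta|\les\delta^{-1/4}$. Hence, if $c$ and $\delta$ are small enough, $T\beta(\nu)\subset\theta_{\delta A\nu}$ for every $\nu\in\Lambda$.

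The inequality \eqref{eqn:rlp} is invariant under invertible affine maps of frequency space. It therefore holds, with the same constant, for functions with Fourier supports in the sets $\{\beta(\nu)\}_{\nu\in\Lambda}$. For any $z\in\R^d$, the affine map
\[ (\zeta,\omega)\mapsto(\zeta+z,\ \omega+\nabla Q(z)\cdot\zeta+Q(z)) \]
takes $\beta(\nu)$ to $\beta(\nu+z)$. So the inequality also holds for each translated family $\{\beta(\nu+z)\}_{\nu\in\Lambda}$.

Let $\{\psi_j\}$ be a smooth partition of unity on $\R^d$ by lattice translates of one function supported in a ball of radius $c/2$, and let $F_j=\psi_j(D_x)F$. By the maximality of $\Xi$, every $\zeta$ with $|\zeta|\leq\delta^{-1/4}+1$ is within distance $O(1)$ of $\Lambda$. Thus, if $Z$ is a finite $c/2$-net of a sufficiently large fixed ball, each nonzero $F_j$ has Fourier support in $\beta(\nu_j+z_j)$ for some $\nu_j\in\Lambda$ and $z_j\in Z$. Each pair $(\nu,z)$ occurs for $O(1)$ indices $j$. We may therefore split the indices into $O(1)$ classes, in each of which $z_j$ is constant and the $\nu_j$ are distinct. Applying the inequality to each class gives
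\[ \norm{F}_p\les C_p(\delta)\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_p. \]
By Lemma \ref{lem:pt} and the bound $|\chi|^p\les w$, we get
\begin{equation}\label{eqn:smooth}
\int_{-1}^1\norm{u(t)}_p^p\,dt\les C_p(\delta)^p\int_\R\big\||u(t)|^2*W\big\|_q^q\,w(t)\,dt.
\end{equation}
The integral on the right is finite and positive. Comparison with \eqref{eqn:wave} yields $C_p(\delta)\ges k^\gamma$, which is \eqref{eqn:lower}.

For \eqref{eqn:upper}, let $1<q<2$ and write
\[ |f|^{2q}=\big(|f|^4G^{q-2}\big)^{q-1}\big(|f|^2G^{q-1}\big)^{2-q}. \]
H\"older's inequality and \eqref{eqn:weight} give
\[ \int|f|^{2q}\les(q-1)^{-(q-1)}\int S^{2q}\les\int S^{2q} \]
uniformly in $q$. The case $p=4$ follows by letting $q\to2$.

\subsection{Proof of Corollary \ref{cor:mult}}
Take $Q(\zeta)=|\zeta|^2/2$ and $T(\zeta,\omega)=(\delta\zeta,-1+\delta^2\omega)$. Put $\eta(\zeta,\omega)=T(\zeta,Q(\zeta)+\omega)$. For $|\zeta|\leq3\delta^{-1/4}$ and $|\omega|\leq2$ we have
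\begin{equation}\label{eqn:sphere}
|\eta(\zeta,\omega)|^2=1-2\delta^2\omega+O(\delta^3).
\end{equation}
If $c$ and $\delta$ are small, the denominator in
\[ m_\alpha(\zeta,\omega)=\frac{\phi_\alpha(\eta(\zeta,\omega))}{\sum_{\alpha'}\phi_{\alpha'}(\eta(\zeta,\omega))},\qquad|\zeta|\leq2\delta^{-1/4},\quad|\omega|\leq c, \]
is therefore bounded away from zero.

Consider a point $(\zeta,\omega)$ of this region with $\eta(\zeta,\omega)\in E_\alpha$. By \eqref{eqn:sphere}, $\eta$ maps the unit ball about this point into a fixed dilate of $E_\alpha$. Since $\eta$ is a quadratic polynomial, its derivatives at the point are bounded in the normalized coordinates of $E_\alpha$. Hence the derivatives of $m_\alpha$ of each order are uniformly bounded. Moreover, $m_\alpha$ vanishes unless $\zeta$ lies in a ball of radius $O(1)$, and these balls have bounded overlap.

Define $f$ by $(\wh f\sum_\alpha\phi_\alpha)\circ T=\wh F$, with $\wh f\circ T=0$ off the support of $\wh F$. After the modulation and linear change of variables associated with $T$, and up to a common constant factor, $\sum_\alpha\phi_\alpha(D)f$ becomes $F$ and $\phi_\alpha(D)f$ becomes $\psi_{\alpha,t}(D_x)u(t)$. Here
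\[ \psi_{\alpha,t}(\zeta)=\frac{\varrho(\delta^{1/4}\zeta)}{2\pi}\int e^{it\omega}\wh\chi(\omega)m_\alpha(\zeta,\omega)\,d\omega, \]
and $\varrho$ is a smooth function supported in $|\zeta|<2$ and equal to $1$ for $|\zeta|\leq1$. Two integrations by parts give $\norm{\psi_{\alpha,t}}_{C^d}\les w(t)$. Lemma \ref{lem:pt} now yields \eqref{eqn:smooth} with $K$ in place of $C_p(\delta)$, and so $K\ges k^\gamma$.

\section{Concentration of Schr\"odinger waves: Proof of \eqref{eqn:wave}}\label{sec:wave}
Put $\sigma=q-1$ and $r=d-1$. Our assumptions give $r\geq1$ and $0<\sigma\leq1/d$, so that $0<r\sigma<1$.

We first work in one space variable. Let $\psi\geq0$ be smooth and supported in $[-1/4,1/4]$, with integral $1$, and let
\[ \vp(x,t)=\int e^{i(x\zeta+t\zeta^2/2)}\psi(\zeta)\,d\zeta. \]
The norm $\norm{\vp(t)}_2$ is constant, and
\begin{equation}\label{eqn:big}
|\vp(x,t)|\geq1/2\qquad\text{for }|x|\leq1,\ |t|\leq4.
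\end{equation}
By van der Corput's lemma when $|x|\leq|t|$, and integration by parts when $|x|>|t|$,
\begin{equation}\label{eqn:decay}
|\vp(x,t)|^2\les|t|^{-1}w(x/t)\qquad\text{for }|t|\geq1.
\end{equation}

Let $N=2^k$. For an integer $0\leq v<N$ with binary expansion $v=\sum_{i=1}^k\epsilon_i2^{k-i}$, define
\[ b_v=\sum_{i=1}^k\epsilon_i2^{k-i}\frac ik,\qquad x_v(t)=b_v-tv=\sum_{i=1}^k\epsilon_i2^{k-i}\Big(\frac ik-t\Big). \]
The function
\[ \vp_v(x,t)=e^{i(xv+tv^2/2)}\vp(x-x_v(t),t) \]
is a wave for the form $\zeta^2/2$, with frequencies in $|\zeta-v|\leq1/4$. Set
\[ \rho(x,t)=\sum_v|\vp_v(x,t)|^2,\qquad\mu(t)=\frac1N\int\rho(x,t)^q\,dx. \]
The first lemma is the usual compression of the lines $x_v$. The second shows that, on average, no compression remains at large times.

\begin{lem}[cf. \cite{Keich}]\label{lem:in}
If $0\leq t\leq1/2$, then $\mu(t)\ges k^\sigma$.
\end{lem}
\begin{proof}
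Let $i_1=\lfloor kt\rfloor\leq k/2$. The digits with $i>i_1$ contribute to $x_v(t)$ an amount between $0$ and
\[ \sum_{i>i_1}2^{k-i}\,\frac{i-i_1}k\leq\frac{2^{k-i_1+1}}k. \]
Hence the set $E=\bigcup_v[x_v(t)-1,x_v(t)+1]$ satisfies
\[ |E|\leq2^{i_1}\big(2^{k-i_1+1}/k+2\big)\les N/k. \]
By \eqref{eqn:big} we have $\int_E\rho\,dx\ges N$, and H\"older's inequality gives $\int\rho^q\,dx\ges N^q|E|^{-\sigma}\ges Nk^\sigma$.
\end{proof}

\begin{lem}\label{lem:out}
If $\tau\geq4$, then $\int_{\tau\leq|t|\leq2\tau}\mu(t)^{1/\sigma}\,dt\les1$.
\end{lem}
\begin{proof}
Since $\norm{\rho(t)}_1\sim N$, H\"older's inequality gives $\mu(t)^{1/\sigma}\les N^{-1}\norm{\rho(t)}_2^2$. By \eqref{eqn:decay} and the bound $w*w\les w$, it suffices to show that
\[ \sum_{v,v'}J_{v,v'}\les N,\qquad J_{v,v'}=\frac1\tau\int_{\tau\leq|t|\leq2\tau}w\Big(\frac{x_v(t)-x_{v'}(t)}\tau\Big)dt. \]
The diagonal contributes $2N$. Suppose that $D=v-v'>0$. Let $i_0$ be the first place where the digits of $v$ and $v'$ differ, and let $l=k-i_0$. Then
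\[ \Big|b_v-b_{v'}-\frac{i_0}kD\Big|\leq\sum_{i>i_0}2^{k-i}\,\frac{i-i_0}k\leq\frac{2^{l+1}}k. \]
If $D\geq2^{l+1}/k$, it follows that $|b_v-b_{v'}|\leq2D$. Then $|x_v(t)-x_{v'}(t)|\geq\tau D/2$ for $|t|\geq\tau$, and $J_{v,v'}\les D^{-2}$. These pairs contribute $O(N)$.

For the remaining pairs, integration over all $t\in\R$ gives $J_{v,v'}\leq\pi/D$. The interval $(v',v]$ contains an odd multiple of $2^l$, and there are $N2^{-l-1}$ such multiples in $(0,N)$. So at most $DN2^{-l-1}$ pairs have given values of $l$ and $D$. Their total contribution is at most
\[ \sum_{l=0}^{k-1}\ \sum_{1\leq D<2^{l+1}/k}\pi N2^{-l-1}\leq\pi N.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
Define $M$ by
\[ M^{2(1-r\sigma)}=k^{r\sigma}. \]
Then $M^\sigma=k^{p\gamma}$, and $M\geq2$ for large $k$. For $1\leq i\leq r$ let $g_i=\sum_v\pm\vp_v$, where all the signs are chosen independently and uniformly. Put
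\[ \mathcal{P}(t)=\prod_{i=1}^r\norm{g_i(t)}_p^p,\qquad I_0=\int_{|t|\leq4}\mathcal{P}(t)\,dt,\qquad I_1=\int_{|t|>4}\mathcal{P}(t)\,w(t/M^2)\,dt. \]
By independence and Khintchine's inequality, $\E\,\mathcal{P}(t)\sim N^r\mu(t)^r$. Lemma \ref{lem:in} gives $\E I_0\ges N^rk^{r\sigma}$. Since $0<r\sigma<1$, Lemma \ref{lem:out} and H\"older's inequality give
\[ \E I_1\les N^r\sum_{\tau=4,8,16,\dots}\tau^{1-r\sigma}w(\tau/M^2)\les N^rM^{2(1-r\sigma)}=N^rk^{r\sigma}. \]
We may therefore fix the signs so that
\begin{equation}\label{eqn:time}
I_1\les I_0.
\end{equation}

Now define
\[ u(x,t)=\vp(Mx_d,M^2t)\prod_{i=1}^rg_i(Mx_i,M^2t), \]
where a factor is replaced by its complex conjugate if the corresponding sign in $Q$ is negative. This is a nonzero $Q$-wave of frequency at most $\sqrt d\,M2^k$, which is less than $3^k$ for large $k$. By \eqref{eqn:big},
\begin{equation}\label{eqn:lhs}
\int_{-1}^1\norm{u(t)}_p^p\,dt\ges M^{-d-2}I_0.
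\end{equation}

The function $|u(t)|^2*W$ is a product of functions of one variable. We apply Young's inequality in two different ways:
\begin{align*}
\big\||g_i(M\,\cdot\,,s)|^2*w\big\|_q^q&\leq M^{-1}\norm{g_i(s)}_p^p\,\norm{w}_1^q,\\
\big\||\vp(M\,\cdot\,,s)|^2*w\big\|_q^q&\leq\big(M^{-1}\norm{\vp(s)}_2^2\big)^q\,\norm{w}_q^q\les M^{-1-\sigma}.
\end{align*}
It follows that
\[ \int_\R\big\||u(t)|^2*W\big\|_q^q\,w(t)\,dt\les M^{-d-2-\sigma}(I_0+I_1). \]
Together with \eqref{eqn:time}, \eqref{eqn:lhs} and $M^\sigma=k^{p\gamma}$, this proves \eqref{eqn:wave}.
\end{proof}

\section{Almost orthogonality of truncated products: Proof of \eqref{eqn:weight}}\label{sec:weight}
In this section $n=2$, and all constants are independent of $q\in(1,2)$. List the points of $\Xi$ as $\xi_1<\dots<\xi_N$, so that $\delta\leq\xi_{j+1}-\xi_j\leq2\delta$. Let $f_j=f_{\xi_j}$ and $v_j=\phi'(\xi_j)$. We can write
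\[ f_j(x,t)=e^{i(x\xi_j+t\phi(\xi_j))}u_j(x,t),\qquad u_j=U_j\circ L_j, \]
where $L_j(x,t)=(\delta(x+tv_j),\delta^2t)$ and $\wh{U_j}$ is supported in $[-a,a]^2$. Define
\[ \Gamma_j(y,s)=\int|U_j(y-y',s)|^2w(y')\,dy',\qquad\tilde\Gamma_j(y,s)=\int\Gamma_j(y,s-s')w(s')\,ds', \]
and
\[ g_j=\Gamma_j\circ L_j,\qquad\tilde g_j=\tilde\Gamma_j\circ L_j,\qquad G=\sum_jg_j+2\max_j\tilde g_j. \]
Note that $G>0$. The functions $\tilde g_j$ are averages over tubes in different directions, and estimating their sum would introduce a Kakeya logarithm. For this reason only their maximum enters $G$.

For a function $\kappa$ on $\R$, write $\kappa_\delta(x)=\delta\kappa(\delta x)$. From now on $*$ denotes convolution in $x$ only. Since $g_j=|f_j|^2*w_\delta$, Young's inequality gives
\begin{equation}\label{eqn:G}
\int G^q+\sum_j\int\tilde g_j^{\,q}\les\int S^{2q}+\sum_j\int|f_j|^{2q}\les\int S^{2q}.
\end{equation}
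From $w(y+y')\leq2(1+y'^2)w(y)$ we get
\begin{equation}\label{eqn:slow}
g_j(x+x',t)\leq2(1+\delta^2x'^2)\,g_j(x,t),
\end{equation}
and the same bound holds for $\tilde g_j$ and $G$.

The first estimate in \eqref{eqn:weight} is local orthogonality. Let $\kappa\geq\ind_{[-1,1]}$ be an even Schwartz function with $\wh\kappa$ supported in $[-1,1]$. Then $(f_j\overline{f_{j'}})*\kappa_\delta=0$ unless $|j-j'|\leq2a+1$, and so $|f|^2*\kappa_\delta\les G$. By \eqref{eqn:slow}, $G^{q-1}\les G^{q-1}*\kappa_\delta$. Hence
\[ \int|f|^2G^{q-1}\les\int(|f|^2*\kappa_\delta)\,G^{q-1}\les\int G^q, \]
and \eqref{eqn:G} applies.

We turn to the second estimate. Below, $(j,m)$ ranges over the pairs with $1\leq j<j+m\leq N$. Put
\[ h_{i,m}=g_i+m^{-2}\tilde g_i,\qquad H_{j,m}=\sum_{i=j}^{j+m}h_{i,m}. \]
Since $(m+1)m^{-2}\leq2$, we have $H_{j,m}\leq G$. The next lemma shows that $H_{j,m}$ varies slowly with respect to the vector fields
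\[ X=\delta^{-1}\partial_x,\qquad Y_{j,m}=(m\delta^2)^{-1}(\partial_t-v_j\partial_x). \]

\begin{lem}\label{lem:der}
We have $|X^lu_i|^2\les g_i\les\tilde g_i$ for $l=0,1,2$. If $j\leq i\leq j+m$, and $Z$ is the identity or a product of at most two of the operators $X$, $Y_{j,m}$, then
\[ |Zu_i|^2+|Zh_{i,m}|\les h_{i,m}. \]
\end{lem}
\begin{proof}
We drop the index $i$ from $U$, $\Gamma$ and $\tilde\Gamma$, and consider derivatives of order at most two. The function $U$ is reproduced by convolution with a fixed Schwartz function in either variable. By Cauchy--Schwarz,
\[ |\partial_y^lU|^2\les\Gamma,\qquad|\partial_y^l\partial_s^{l'}U|^2\les\int|\partial_s^{l'}U(y-y',s)|^2w(y')\,dy'\les\tilde\Gamma. \]
In particular $\Gamma\les\tilde\Gamma$. Using these bounds, Cauchy--Schwarz and $|w'|+|w''|\les w$, we also get
\[ |\partial_y^l\Gamma|\les\Gamma,\qquad|\partial_y^l\partial_s\Gamma|\les(\Gamma\tilde\Gamma)^{1/2},\qquad|\partial_s^2\Gamma|+|\partial_y^l\partial_s^{l'}\tilde\Gamma|\les\tilde\Gamma. \]
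In the coordinates $(y,s)=L_i(x,t)$,
\[ X=\partial_y,\qquad Y_{j,m}=\frac1m\partial_s+\frac{v_i-v_j}{m\delta}\partial_y, \]
and $|v_i-v_j|\les m\delta$. Thus every $s$-derivative comes with a factor $1/m$. The lemma follows, because $m^{-1}(\Gamma\tilde\Gamma)^{1/2}\leq\Gamma+m^{-2}\tilde\Gamma$.
\end{proof}

Fix $\lambda>0$ and a smooth function $\vartheta$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define the truncated products
\[ F_{j,m}=\vartheta(H_{j,m}/\lambda)\,f_{j+m}\overline{f_j},\qquad B=\sum_{j,m}F_{j,m}. \]
Then
\begin{equation}\label{eqn:expand}
|f|^2=S^2+2\operatorname{Re}B\qquad\text{on }\{G\leq\lambda\}.
\end{equation}
Let
\[ b_{j,m}=\xi_{j+m}-\xi_j\in[m\delta,2m\delta],\qquad v_{j,m}=\frac{\phi(\xi_{j+m})-\phi(\xi_j)}{b_{j,m}}. \]
We have $F_{j,m}=e^{ib_{j,m}(x+tv_{j,m})}A_{j,m}$, where $A_{j,m}=\vartheta(H_{j,m}/\lambda)u_{j+m}\overline{u_j}$. For $Z$ as in Lemma \ref{lem:der}, the chain rule gives $|Z[\vartheta(H_{j,m}/\lambda)]|\les\ind_{\{H_{j,m}\leq2\lambda\}}$. Consequently,
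\begin{align}
|X^lA_{j,m}|&\les g_j+g_{j+m}\qquad(l=0,1,2),\label{eqn:AX}\\
|ZA_{j,m}|^2&\les\ind_{\{H_{j,m}\leq2\lambda\}}\,h_{j,m}\,h_{j+m,m}.\label{eqn:AZ}
\end{align}

Let $P$ be convolution in $x$ with $\kappa_\delta$, where $\kappa$ is now a Schwartz function with $\wh\kappa=1$ on $[-1,1]$.

\begin{lem}\label{lem:ortho}
We have $|PB|\les G$ and
\[ \norm{B-PB}_2^2\les\sum_{j,m}\int_{\{H_{j,m}\leq2\lambda\}}h_{j,m}\,h_{j+m,m}. \]
\end{lem}
\begin{proof}
Integrate by parts twice in the convolution defining $PF_{j,m}$. By $b_{j,m}\geq m\delta$, \eqref{eqn:AX} and \eqref{eqn:slow}, we get $|PF_{j,m}|\les m^{-2}(g_j+g_{j+m})$. Summing in $j$ and $m$ proves the first claim.

For the second, set
\[ \alpha_{j,m}=\frac{\zeta-b_{j,m}}\delta,\qquad\beta_{j,m}=\frac{\omega-b_{j,m}v_{j,m}-v_j(\zeta-b_{j,m})}{m\delta^2}, \]
and $R_{j,m}(\zeta,\omega)=1+\alpha_{j,m}^2+\beta_{j,m}^2$. Plancherel's theorem and \eqref{eqn:AZ} give
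\[ \int R_{j,m}^2\,|\wh{F_{j,m}}|^2\sim\norm{(1-X^2-Y_{j,m}^2)A_{j,m}}_2^2\les\int_{\{H_{j,m}\leq2\lambda\}}h_{j,m}\,h_{j+m,m}. \]
The multiplier of $I-P$ is bounded and vanishes for $|\zeta|\leq\delta$. By Cauchy--Schwarz, it is therefore enough to prove that
\begin{equation}\label{eqn:overlap}
\sum_{j,m}R_{j,m}(\zeta,\omega)^{-2}\les1\qquad\text{for }|\zeta|\geq\delta.
\end{equation}

Fix such a point $(\zeta,\omega)$ and $D\geq1$. We count the pairs with $|\alpha_{j,m}|\leq D$ and $|\beta_{j,m}|\leq D$. For these, $m\delta\leq|\zeta|+D\delta\leq2D|\zeta|$. Since $|v_j-v_{j,m}|\les m\delta$,
\[ |\omega-v_{j,m}\zeta|=|m\delta^2\beta_{j,m}+(v_j-v_{j,m})\delta\alpha_{j,m}|\les Dm\delta^2\les D^2\delta|\zeta|. \]
Thus $b_{j,m}=\zeta+O(D\delta)$ and $v_{j,m}=\omega/\zeta+O(D^2\delta)$.

Now $v_{j,m}=V(\xi_j,b_{j,m})$, where $V(\xi,b)=\int_0^1\phi'(\xi+sb)\,ds$. Since $\phi''$ does not vanish, $|\partial_\xi V|\sim1$ and $|\partial_bV|\les1$. Let $(j,m)$ and $(j',m')$ be two of our pairs, with $b:=b_{j,m}\leq b_{j',m'}$. Then
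\[ |\xi_j-\xi_{j'}|\les|V(\xi_j,b)-V(\xi_{j'},b)|\les|v_{j,m}-v_{j',m'}|+|b_{j',m'}-b|\les D^2\delta. \]
So there are $O(D^2)$ possible values of $j$, and for each of them $O(D)$ values of $m$. Summing $D^3\cdot D^{-4}$ over dyadic $D\geq1$ gives \eqref{eqn:overlap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weight}]
Only the second estimate in \eqref{eqn:weight} remains. By Lemma \ref{lem:der}, $S^2\les G$. So \eqref{eqn:expand} and Lemma \ref{lem:ortho} give, for every $\lambda>0$,
\[ \int_{\{G\leq\lambda\}}|f|^4\les\int_{\{G\leq\lambda\}}G^2+\sum_{j,m}\int_{\{H_{j,m}\leq2\lambda\}}h_{j,m}\,h_{j+m,m}. \]
Multiplying by $(2-q)\lambda^{q-3}$ and integrating over $\lambda>0$, we obtain
\begin{equation}\label{eqn:last}
\int|f|^4G^{q-2}\les\int G^q+\int\sum_{j,m}H_{j,m}^{q-2}\,h_{j,m}\,h_{j+m,m}.
\end{equation}
Here and below, a term with a vanishing factor $g$ or $h$ is read as zero. We expand
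\[ h_{j,m}\,h_{j+m,m}=g_jg_{j+m}+m^{-2}\big(\tilde g_j\,h_{j+m,m}+g_j\,\tilde g_{j+m}\big). \]

For the first term, we use that $s\mapsto s^{q-2}$ is decreasing. For each $j$,
\[ \sum_mH_{j,m}^{q-2}g_{j+m}\leq\sum_m(g_{j+1}+\dots+g_{j+m})^{q-2}g_{j+m}\leq\int_0^Gs^{q-2}\,ds=\frac{G^{q-1}}{q-1}. \]
After multiplication by $g_j$ and summation in $j$, this contributes at most $G^q/(q-1)$.

For the second term, we use $H_{j,m}\geq\max(g_j,h_{j+m,m})$ and $h_{i,m}\les\tilde g_i$. Its contribution is at most
\[ \sum_{j,m}m^{-2}\big(\tilde g_j\,h_{j+m,m}^{q-1}+g_j^{q-1}\,\tilde g_{j+m}\big)\les\sum_{j,m}m^{-2}\big(\tilde g_j^{\,q}+\tilde g_{j+m}^{\,q}\big)\les\sum_j\tilde g_j^{\,q}. \]
Inserting both bounds in \eqref{eqn:last} and applying \eqref{eqn:G} completes the proof.
\end{proof}

\end{document}
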